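\documentclass[12pt,oneside]{amsart}
\usepackage{geometry,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\UU}{\mathbb{U}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\Cov}{G\text{-}\mathrm{Cov}(D)}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\codim}{codim}
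\DeclareMathOperator{\length}{length}

\begin{document}

\title{Wilder McKay correspondences via Hensel's lemma}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Yasuda formulated a motivic McKay correspondence for non-linear actions
of finite groups over a complete discrete valuation ring, and later
established it in equal characteristic by integration on wild
Deligne--Mumford stacks. We give an elementary proof, which also works
in mixed characteristic. The integral over the space of covers has to be
taken in families: we show that the original pointwise formulation is
false. We also deduce the correspondence for linear actions, and reduce
Yasuda's weight formula for hyperplanes in permutation representations
to a block triangular determinant.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In characteristic zero, Batyrev \cite{Bat} and Denef and Loeser
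\cite{DL02} expressed stringy invariants of a quotient singularity as
sums over conjugacy classes. Yasuda proposed that, for a wild action,
the sum should become an integral over a space of Galois covers of a
formal disk. His paper \cite{Y16} has two principal statements. One is a
McKay correspondence for non-linear actions, conjectured there and
checked in two examples. The other, proved there, is a formula for the
weights of a hyperplane in a permutation representation. Our aim is to
give simple proofs of both.

Let $D=\Spec\cO_D$, where $\cO_D$ is a complete discrete valuation ring
of any characteristic with algebraically closed residue field $k$. Let a
finite group $G$ act faithfully on a normal affine $D$-variety $Y$, and
put $X:=Y/G$. Let $\fY$ and $\fX$ be centered log structures on $Y$ and
$X$ for which the quotient morphism is crepant. A $G$-cover $E$ of $D$,
with a component $F$ of stabilizer $H$, determines a normalized
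untwisting variety $\fY^{|F|,\nu}$ with an action of the centralizer
$C_G(H)$. These notions are all recalled in the text.

\begin{thm}[Theorem \ref{thm:main}; cf.\ {\cite[Conjecture 1.3]{Y16}}]
\label{thm:intro}
With the integral taken in families, the equality
\[
M_\st(\fX)=\int_{\Cov}M_{\st,C_G(H)}(\fY^{|F|,\nu})\,d\tau
\]
holds. In particular, either side converges if the other does.
\end{thm}

The integrand is built from classes of jet spaces which vary with $E$.
To integrate \emph{in families} is to take the classes of their total
spaces (Definition \ref{def:family}). In \cite{Y16} the integral of a
function $\Phi$ is instead defined from its values, as
$\sum_a[\Phi^{-1}(a)]\,a$. This ignores monodromy, and we show in
Section \ref{sec:example} that the equality is then false. Yasuda's
later proof \cite{Y24} also uses total spaces. For linear actions, we
recover the formulas in their original pointwise shape.

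\begin{cor}[Corollary \ref{cor:linear}]
Let $G$ act linearly and faithfully on $V=\bA^d_D$, with $V\to X=V/G$
\'etale in codimension one. Let $o\in X(k)$ be the image of the origin.
Then
\[
M_\st(X)=\int_{\Cov}\LL^{d-\bv_V}\,d\tau,\qquad
M_\st(X)_o=\int_{\Cov}\LL^{\bw_V}\,d\tau .
\]
\end{cor}

Here $\bw_V$ is the weight function in the revised form of \cite{Y17};
see Remark \ref{rem:w}. The second principal statement of \cite{Y16}
computes the function $\bv$ in the following situation. Let $G$ permute
the coordinates of $V=\bA^d_D$. Let $V'\subset V$ be the hyperplane
defined by an invariant form $f=\sum f_ix_i$, some coefficient of which
is a unit. Given $E$, number the coordinates so that $1,\dots,l$
represent the $H$-orbits. Let $H_j\subset H$ be the stabilizer of $j$,
put $C_j:=F/H_j$, and let $d_{C_j/D}$ be the discriminant exponent.

\begin{thm}[{\cite[Proposition 1.4 and Corollary 11.4]{Y16}}]
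\label{thm:hyperplane}
We have
\[
\bv_{V'}(E)=\frac12\sum_{j=1}^{l}d_{C_j/D}
-\min_{1\le j\le l}\left(\ord f_j+
\left\lfloor\frac{d_{C_j/D}}{[C_j:D]}\right\rfloor\right).
\]
\end{thm}

The proof in \cite{Y16} computes the boundary divisor of an untwisting
variety in two ways, using the adjunction formula, and quotes a
comparison of $\bv_V$ with the Artin conductor. Ours is one change of
basis, and depends only on Definition \ref{def:v}.

The closest earlier results to Theorem \ref{thm:intro} are both due to
Yasuda. He proved its point-counting version with $p$-adic measures
\cite{Y17}. He proved the motivic version over $k[[t]]$, in the greater
generality of stacks, in \cite{Y24}; see also \cite[Section 9]{Y21}. That
proof uses moduli of formal torsors constructed with Tonini (see
\cite{TY}), untwisting by Hom stacks, and motivic integration on formal
Deligne--Mumford stacks. The mixed characteristic case is posed as a
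problem in \cite[Section 10]{Y21}, and we know of no earlier proof of it.

We use none of these constructions, nor any existing change of variables
formula. Instead we choose $G$-invariant \'etale coordinates $z$ on a
dense open subset of $Y$. Hensel's lemma shows that $z$ maps a congruence
class of $G$-arcs bijectively onto a coset of a lattice, uniformly in the
cover. This has two consequences. First, isomorphism of covers is a
constructible relation on jets of $X$, which provides the moduli spaces.
Second, the jet spaces of $X$ and the twisted jet spaces of $Y$ are
quotients of one set, with cosets as fibers, which gives the equality of
integrals.

Several ideas are borrowed. The plan of comparing measures on the generic
fiber follows \cite{Y17}. For the trivial group, Lemma \ref{lem:hensel}
is a familiar type of linearization; compare \cite[Lemma 3.4]{DL99} and
\cite{CRV}. Describing extensions by truncated equations goes back to
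Krasner \cite{Kra}; see \cite{Y24b} for motivic versions of his formula.
The function $\bv$ is a case of Fr\"ohlich's module resolvent \cite{Fro},
and its relation to discriminants is from \cite{WY}.

Sections \ref{sec:motivic} and \ref{sec:arcs} contain preliminaries. We
prove Theorem \ref{thm:intro} in Sections \ref{sec:hensel} to
\ref{sec:nonlinear}, and treat linear actions in Section
\ref{sec:linear}. Section \ref{sec:example} gives the counterexample to
the pointwise formulation, and Section \ref{sec:hyperplane} proves
Theorem \ref{thm:hyperplane}.

\subsection{Convention and notation}

We write $\cO_Z$ for the coordinate ring of an affine scheme $Z$, and
$K(Z)$ for the function field of an integral one. A \emph{$D$-variety} is
an integral, flat, separated, generically smooth $D$-scheme of finite
type; $d$ denotes its relative dimension.

Fix a uniformizer $t$ of $\cO_D$ and an algebraically closed field $\UU$
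of infinite transcendence degree over $k$. In order to see the non-closed
points of arc spaces, we take arcs with values in the ring $\cO$, which
is $\UU[[t]]$ in equal characteristic and $\cO_D\otimes_{W(k)}W(\UU)$ in
mixed characteristic. Its fraction field is $K$. The valuation $\ord$ on
$\overline K$ is normalized by $\ord t=1$, and the order of a vector is
the least order of its entries. Every element of $\cO$ is uniquely a sum
$\sum_{i\ge0}[a_i]t^i$ of constant or Teichm\"uller lifts. We call the
$a_i\in\UU$ its \emph{digits}.

\section{Motivic integration and stringy motifs}\label{sec:motivic}

\subsection{Constructible sets}

A \emph{constructible set} is the set of $\UU$-points of a constructible
subset of a $k$-variety. A map is \emph{constructible} if its graph is.
By Chevalley's theorem, conditions formed from constructible ones with
quantifiers are constructible. Digits identify $\cO/t^n$ with $\UU^n$,
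and the ring operations are constructible. So $Z(\cO/t^n)$ is a
constructible set for any affine $D$-scheme $Z$ of finite type. We use
three classical facts.

\begin{itemize}
\item[(C1)] A covering of a constructible set by constructible subsets
has a finite subcovering (compactness of the constructible topology).
\item[(C2)] The classes of a constructible equivalence relation are the
fibers of a constructible map (elimination of imaginaries \cite{Poi}).
Thus the quotient is a constructible set, uniquely up to constructible
bijection.
\item[(C3)] For each $n$ and all large $n'$, the sets $Z(\cO)$ and
$Z(\cO/t^{n'})$ have the same image in $Z(\cO/t^n)$. This holds over
every complete discrete valuation ring \cite{Gre}.
\end{itemize}

For $A\subset Z(\cO)$, let $A/t^n$ be its image in $Z(\cO/t^n)$. A
\emph{cylinder} is the preimage in $Z(\cO)$ of a constructible subset of
some $Z(\cO/t^n)$. If $A$ is a cylinder, then by (C3) every $A/t^n$ is
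constructible. Moreover, its points over an algebraically closed field
$k\subset k'\subset\UU$ lift to arcs in $A$ with digits in $k'$. A map on
$A$ is called constructible if it factors through a constructible map on
some $A/t^n$.

\subsection{Classes}

Take the Grothendieck ring of $k$-varieties and impose $[Z]=[Z']$ for
every bijective morphism $Z\to Z'$. Adjoin $\LL^{\pm1/r}$, where
$\LL=[\bA^1_k]$ and $r$ is sufficiently divisible, and complete with
respect to dimension. Call the result $\cR$. Constructible bijections
preserve classes in $\cR$, as one sees by projecting from the graph. For
a constructible function $\phi$ with finitely many values in
$\frac1r\mathbb Z$ on a constructible set $S$, put
\[
\int_S\LL^\phi\,d\tau:=\sum_a[\phi^{-1}(a)]\LL^a .
\]
A countable sum $\sum[Z_i]\LL^{a_i}$ is set equal to $\infty$ unless
$\dim Z_i+a_i\to-\infty$. The Poincar\'e polynomial shows that leading
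terms in such a sum cannot cancel. So the sum may be regrouped freely,
whether or not it converges.

\begin{lem}\label{lem:coset}
Let $P\subset S\times(\cO/t^N)^d$ be constructible. Suppose that each
fiber $P_s$ is a coset of a submodule of length $\lambda(s)$. Then
$\lambda$ is constructible and $[P]=\int_S\LL^\lambda\,d\tau$.
\end{lem}

\begin{proof}
Order the $Nd$ digits by increasing power of $t$. Let $M_i$ be the
submodule where the first $i$ digits vanish. For a submodule $M$, the
image of $M\cap M_{i-1}$ in $M_{i-1}/M_i=\UU$ is zero or everything, and
the second case occurs for $\length M$ indices $i$. On a coset of $M$,
the $i$-th digit is determined by the earlier ones in the first case, and
is arbitrary in the second. So for each $s$, some set $I$ of
$\lambda(s)$ digits maps $P_s$ bijectively onto $\UU^I$. For fixed $I$,
bijectivity is a constructible condition on $s$, and it forces
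$\sharp I=\dim P_s=\lambda(s)$. Partition $S$ accordingly.
\end{proof}

\subsection{Stringy motifs}

A \emph{centered log structure} on a normal $D$-variety $X$ is a triple
$\fX=(X,\Delta,W)$. The \emph{center} $W$ is a closed subset of the
special fiber $X_0$. The \emph{boundary} $\Delta$ is a $\mathbb
Q$-divisor such that $r(K_{X/D}+\Delta)$ is Cartier. We view the
associated invertible sheaf $\omega_\fX^{[r]}$ as a sheaf of rational
$r$-fold $d$-forms. A generically \'etale morphism $q\colon\fY\to\fX$ is
\emph{crepant} if $q^*\omega_\fX^{[r]}=\omega_\fY^{[r]}$ and the center
of $\fY$ is $q^{-1}(W)$.

Define a fractional ideal $I$ by
$(\bigwedge^d\Omega_{X/D})^{\otimes r}/\mathrm{tors}
=I\cdot\omega_\fX^{[r]}$, and put $\ff_\fX:=\frac1r\ord I$. The
\emph{stringy motif} $M_\st(\fX)$ is the motivic integral of
$\LL^{\ff_\fX}$ over the arcs centered in $W$. When $\Delta=0$ it is
also written $M_\st(X)_W$, or $M_\st(X)$ if $W=X_0$.

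We need only the following description, which is part of the construction
of the motivic measure (\cite{Seb}, \cite[Chapter 6]{CNS}). Let $X$ be
affine, and let $0\ne h\in\cO_X$ be such that $X[1/th]$ is smooth and
disjoint from $\Delta$. The arcs with $h=0$ form a null set, so
\begin{equation}\label{eq:Mst}
M_\st(\fX)=\sum_{m\ge0}\int_{A_m}\LL^{\ff_\fX}\,d\mu ,
\end{equation}
where $A_m$ is the cylinder of arcs centered in $W$ with $\ord h=m$. On
a cylinder $A$ where $\ord h$ is bounded,
\begin{equation}\label{eq:measure}
\int_A\LL^{\ff_\fX}\,d\mu
=\LL^{d-nd}\int_{A/t^n}\LL^{\ff_\fX}\,d\tau\qquad(n\gg0).
\end{equation}
If a finite group $C$ acts on $\fX$ and fixes $h$, then $M_{\st,C}(\fX)$
is given by the same formulas with $(A_m/t^n)/C$ in place of $A_m/t^n$.

\section{$G$-arcs}\label{sec:arcs}

A \emph{$G$-cover} $E$ is the normalization of $\Spec\cO$ in a
$G$-torsor over $K$. Covers of $D$ are defined likewise, and give covers
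in this sense by base change. Base change creates no new isomorphisms,
since a finite extension of $K(D)$ inside $K$ has ramification index and
residue degree one. We always write $F$ for a component of $E$ and $H$
for its stabilizer. The automorphism group of $E$ is opposite to
$C_G(H)$.

Let $Y$ be an affine $D$-scheme of finite type with a $G$-action. A
\emph{$G$-arc} is an equivariant $D$-morphism $\gamma\colon E\to Y$ from
a $G$-cover. Equivalently, it is an $H$-equivariant point of $Y(\cO_F)$.
Let $J^GY$ be the set of isomorphism classes of pairs $(E,\gamma)$.

Two $G$-arcs with source $E$ are \emph{congruent modulo $t^n$} if they
agree on $\Spec\cO_E/t^n$. Two elements of $J^GY$ are congruent if they
have congruent representatives with the same source. For $B\subset J^GY$,
let $B/t^n$ be the set of congruence classes meeting $B$. An invariant
function takes values in $\cO$ on $G$-arcs. Hence an invariant morphism
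$q\colon Y\to X$ of affine $D$-schemes induces a map $J^GY\to X(\cO)$,
which respects congruences. The next lemma is well known
\cite{DL02,Y17}.

\begin{lem}\label{lem:bij}
Let $h$ be an invariant function such that $G$ acts freely on $Y[1/th]$.
Then each $x\in(Y/G)(\cO)$ with $h(x)\ne0$ is the image of a unique
$\gamma_x\in J^GY$.
\end{lem}

\begin{proof}
The fiber of $Y\to Y/G$ over the generic point of $x$ is a $G$-torsor
over $K$. Its map to $Y$ extends to the associated cover, because
$Y\to Y/G$ is finite. The generic fiber of any $G$-arc over $x$ maps
equivariantly, hence isomorphically, to this torsor.
\end{proof}

\begin{defn}
A \emph{chart} of $Y$ consists of invariant functions
$z=(z_1,\dots,z_d)$ and $h$ such that $z\colon Y[1/th]\to\bA^d_{K(D)}$ is
\'etale. It is \emph{free} if $G$ acts freely on $Y[1/th]$. For a $G$-arc
$\gamma$ with $h(\gamma)\neq0$, let $T_\gamma$ be the $\cO$-module of
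$H$-equivariant $\cO_D$-derivations $\cO_Y\to\cO_F$ along $\gamma$. Put
\[
\Lambda_\gamma:=\{(\partial z_1,\dots,\partial z_d)\mid
\partial\in T_\gamma\}\subset\cO^d .
\]
\end{defn}

Taking the trivial group, we obtain these notions for ordinary arcs. If
$G$ acts faithfully on a $D$-variety $Y$, then $Y\to Y/G$ is generically
a torsor. We then get a free chart with $h\ne0$ by choosing a separating
transcendence basis $z$ in $\cO_{Y/G}$ and a sufficiently divisible $h$.

\begin{defn}\label{def:v}
Let $G$ act linearly on $V=\bA^d_D$. The \emph{tuning module} $\Xi_E$ is
the module of $H$-equivariant points of $V(\cO_F)=\cO_F^d$. By Galois
descent it is free of rank $d$, and a basis $\xi_1,\dots,\xi_d$ of it is
also a basis of $K(F)^d$. We put
\[
\bv_V(E):=\ord\det(\xi_1,\dots,\xi_d)
=\frac1{\sharp H}\length\frac{\cO_F^d}{\cO_F\cdot\Xi_E}.
\]
\end{defn}

Note that $\Xi_E\cap t^n\cO_F^d=t^n\Xi_E$, and that a nonzero polynomial
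on $V$ cannot vanish on all of $t^n\Xi_E$.

\section{Untwisting by Hensel's lemma}\label{sec:hensel}

\begin{lem}\label{lem:hensel}
Given a chart $(z,h)$ of $Y$ and $m\ge0$, there is an integer $c>m$ such
that the following hold for every $G$-cover $E$ and every $G$-arc
$\gamma\colon E\to Y$ with $\ord h(\gamma)\le m$.
\begin{enumerate}
\item We have $t^c\cO^d\subset\Lambda_\gamma$.
\item For $n\ge c$, the map $z$ sends the $G$-arcs $E\to Y$ congruent to
$\gamma$ modulo $t^n$ bijectively onto $z(\gamma)+t^n\Lambda_\gamma$.
\end{enumerate}
\end{lem}

\begin{proof}
We first forget the group. Put $a:=\gamma|_F\in Y(\cO_F)$ and
$R:=\cO_Y[1/th]$. By a \emph{constant} we mean a positive number
independent of $F$ and $a$. Writing $\phi\in R$ as a fraction whose
denominator is a power of $th$, we find a constant $b_\phi$ with
\begin{equation}\label{eq:bound}
\ord\phi(a)\ge-b_\phi,\qquad \ord(\phi(a')-\phi(a))\ge n-b_\phi
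\end{equation}
whenever $n>m$ and $a'\equiv a \bmod t^n$.

Let $y$ be a finite tuple of generators of $\cO_Y$, and let
$y':=\partial y/\partial z$, a matrix over $R$. A derivation
$\cO_Y\to K(F)$ along $a$ is determined by its values on $z$, and these
are arbitrary. So the derivations with values in $\cO_F$ correspond to
\[
\Lambda:=\{\epsilon\in K(F)^d\mid y'(a)\epsilon\text{ is integral}\}
\subset\cO_F^d,
\]
and the equivariant ones to $\Lambda_\gamma=\Lambda\cap K^d$. Applying
\eqref{eq:bound} to the entries of $y'$ proves (1).

Being \'etale over $K(D)[z]$, the ring $R$ has a presentation
$K(D)[z,w_1,\dots,w_s]/(P_1,\dots,P_s)$ with $\partial P/\partial w$
invertible over $R$ \cite[Tag 00U9]{St}. After multiplication by the
inverse of this matrix at $a$, the equation
$P(z(a)+\epsilon,w(a)+\eta)=0$ reads
\[
\eta=w'(a)\epsilon+Q(\epsilon,\eta),
\]
where $Q$ has only terms of degree at least two. By \eqref{eq:bound},
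all coefficients on the right have order at least $-b$ for a constant
$b$. If $\ord\epsilon>2b$, the right side is a contraction of the ball
$\ord\eta>b$ in $K(F)^s$. Its unique fixed point satisfies
$\ord\eta\ge\ord\epsilon-b$, and hence
$\ord(\eta-w'(a)\epsilon)\ge2\ord\epsilon-3b$. Let $a_\epsilon$ be the
resulting $K(F)$-point of $Y$. Expanding $y$ as a polynomial in $z$ and
$w$, we obtain a constant $b'$ with
\[
\ord\bigl(y(a_\epsilon)-y(a)-y'(a)\epsilon\bigr)\ge2\ord\epsilon-b'.
\]

Enlarge $c$ beyond $2b$, $b'$ and all $b+b_{w_i}$, and let $n\ge c$. For
$\epsilon\in t^n\cO_F^d$, the last inequality shows that $a_\epsilon$ is
an $\cO_F$-point congruent to $a$ modulo $t^n$ exactly when
$\epsilon\in t^n\Lambda$. Conversely, if $a'\equiv a\bmod t^n$, then
$a'=a_\epsilon$ for $\epsilon=z(a')-z(a)$, by \eqref{eq:bound} and the
uniqueness of the fixed point. So $z$ maps the congruence class of $a$ in
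$Y(\cO_F)$ bijectively onto $z(a)+t^n\Lambda$.

Now let $g\in H$ act on this class by $a'\mapsto g\circ a'\circ g^{-1}$,
and on $z(a)+t^n\Lambda$ through $\cO_F$. The bijection is equivariant
because $z$ is invariant. Taking fixed points gives (2).
\end{proof}

\begin{cor}\label{cor:lift}
Let $q\colon Y\to X$ be an invariant morphism, and let $(z,h)$ be a chart
of $X$ which pulls back to a chart of $Y$. Take $c$ as above for both $X$
and $Y$, and let $n\ge c$. Let $\gamma\colon E\to Y$ be a $G$-arc with
$\ord h(\gamma)\le m$. If $x\in X(\cO)$ satisfies
\[
x\equiv q\gamma \bmod t^n,\qquad z(x)\equiv z(\gamma)\bmod t^{n+c},
\]
then $x=q\gamma'$ for a $G$-arc $\gamma'\colon E\to Y$ congruent to
$\gamma$ modulo $t^n$.
\end{cor}

\begin{proof}
Since $t^{n+c}\cO^d\subset t^n\Lambda_\gamma$, the lemma for $Y$ gives
$\gamma'\equiv\gamma$ with $z(\gamma')=z(x)$. The injectivity in the
lemma for $X$ gives $q\gamma'=x$.
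\end{proof}

\section{Spaces of $G$-jets and $G$-covers}\label{sec:moduli}

\begin{lem}\label{lem:relation}
For $i=1,2$, let $\phi_i\colon Y_i\to Z$ be equivariant morphisms of
affine $D$-schemes of finite type, and let $(z^{(i)},h_i)$ be a free
chart of $Y_i$. Fix $m$ and $n$. The pairs $(x_1,x_2)$ of arcs of $Y_1/G$
and $Y_2/G$ such that $\ord h_i(x_i)\le m$ and
\[
\phi_1\gamma_{x_1}=\phi_2\gamma_{x_2}\quad\text{in }J^GZ/t^n
\]
form a cylinder.
\end{lem}

\begin{proof}
Call this set $\Sigma$. By Corollary \ref{cor:lift}, it is a union of
congruence classes modulo a fixed power of $t$. So it suffices to show
that its truncations are constructible.

The set $\Sigma$ is the image of the set of $G$-arcs
$\gamma=(\gamma_1,\gamma_2)$ of $Y_1\times Y_2$ with $\ord h_i\le m$ and
$\phi_1\gamma_1\equiv\phi_2\gamma_2\bmod t^n$. The congruence says that
$\psi(\gamma)\in t^n\cO_E$ for finitely many functions $\psi$ on
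$Y_1\times Y_2$. Let $s_j$ be the $j$-th elementary symmetric function of
the $G$-translates of $\psi$. An element is integral exactly when its
characteristic polynomial is. Hence $\psi(\gamma)\in t^n\cO_E$ if and
only if $\ord s_j(\gamma)\ge nj$ for all $j$. Since the $s_j$ are
invariant, Lemma \ref{lem:bij} identifies our set of $G$-arcs with a
cylinder in $((Y_1\times Y_2)/G)(\cO)$. Now apply (C3) and Chevalley's
theorem.
\end{proof}

We apply this in three ways.

\emph{Jets.} Take $Y_1=Y_2=Z=Y$. By (C2), the set
$\{\gamma\in J^GY\mid\ord h(\gamma)\le m\}/t^n$ is a constructible set,
and $x\mapsto\gamma_x\bmod t^n$ is a constructible map. As $m$ grows,
each of these sets is a constructible subset of the next.

\emph{Covers.} Take $Z=D$, and let $Y_1=Y_2=V$ be a faithful linear
representation with a free chart, $h\ne0$. By (C2), the isomorphism
classes of covers admitting a $G$-arc to $V$ with $\ord h\le m$ form a
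constructible set $\mathrm{Cov}_m$. Every cover occurs for some $m$,
since $h$ does not vanish on $\Xi_E$. We put
\[
\Cov:=\bigcup_m\mathrm{Cov}_m ,
\]
and call a subset constructible if it is so in some $\mathrm{Cov}_m$. By
(C3), the $k$-points of $\Cov$ are the $G$-covers of $D$. An integral
$\int_{\Cov}\LL^\phi\,d\tau$ is defined by summing over a countable
partition into constructible sets; by (C1) the partition does not matter.

\emph{Classifying maps.} For any $Y$ with a free chart, the map sending
$x$ to the source of $\gamma_x$ is constructible on the cylinder
$\ord h\le m$. Indeed, it factors through a fixed truncation by Corollary
\ref{cor:lift}. The lemma for $(Y_1,Y_2,Z)=(Y,V,D)$ shows that the
preimage of $\mathrm{Cov}_j$ is constructible, and that the map is
constructible there. By (C1), this preimage is everything for large $j$.
In particular, the structure on $\Cov$ is independent of $V$ and of its
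chart.

\section{The change of variables formula}\label{sec:change}

Let $\fY$ be a $G$-equivariant centered log structure on $Y$, and let
$(z,h)$ be a chart such that $Y[1/th]$ avoids the boundary. Let $\gamma$
be a $G$-arc with $h(\gamma)\ne0$. Choose a basis
$\partial_1,\dots,\partial_d$ of $T_\gamma$ and a generator $\omega$ of
$\omega_\fY^{[r]}$ near $\gamma(F)$, and put
\[
\ff_\fY(\gamma):=-\frac1r\ord
\omega\bigl((\partial_1\wedge\dots\wedge\partial_d)^{\otimes r}\bigr).
\]
For an ordinary arc this is the function of Section \ref{sec:motivic},
because $T_\gamma$ is then the dual of $\gamma^*\Omega_{Y/D}$. Write
$(dz_1\wedge\dots\wedge dz_d)^{\otimes r}=u\,\omega$. Evaluating both
sides on the basis gives
\begin{equation}\label{eq:density}
\ff_\fY=\theta-\ell,\qquad
\theta(\gamma):=\frac1r\ord u(\gamma|_F),\quad
\ell(\gamma):=\length(\cO^d/\Lambda_\gamma).
\end{equation}
We define integrals over sets of $G$-arcs by formula \eqref{eq:measure}.

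\begin{prop}\label{prop:change}
Let $q\colon\fY\to\fX$ be an invariant crepant morphism, with $X$ and $Y$
affine. Let $(z,h)$ be a chart of $X$ which avoids the boundary and pulls
back to a chart of $Y$. Let $B\subset J^GY$ be a union of congruence
classes modulo some power of $t$, on which $\ord h$ is bounded and $q$ is
injective. Suppose that $A:=q(B)$ is a cylinder and that, for large $n$,
the induced map $A\to B/t^n$ is a constructible map to a constructible
set. Then the left side below is well defined, and
\[
\int_B\LL^{\ff_\fY}\,d\mu=\int_A\LL^{\ff_\fX}\,d\mu .
\]
\end{prop}

\begin{proof}
Crepancy gives $\theta(\gamma)=\theta(q\gamma)$. Cover $X$ by finitely
many affine open sets on which $\omega_\fX^{[r]}$ is free. On each, $u$
is a unit away from $th=0$. By \eqref{eq:bound} for $u$ and $u^{-1}$, the
function $\theta$ is bounded on $A$ and its level sets are cylinders. So
we may assume that $\theta$ is constant.

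Take $c$ as in Corollary \ref{cor:lift} and $n$ large. Put
\begin{align*}
P_B&:=\{(\gamma\bmod t^n,\ z(\gamma)\bmod t^{n+c})\mid\gamma\in B\},\\
P_A&:=\{(x\bmod t^n,\ z(x)\bmod t^{n+c})\mid x\in A\}.
\end{align*}
These sets, and the graph of the surjection $P_B\to P_A$ induced by $q$,
are images of $A$ under constructible maps. The surjection is injective,
by Corollary \ref{cor:lift} and the injectivity of $q$ on $B$. Hence
$[P_B]=[P_A]$.

By Lemma \ref{lem:hensel}, the fiber of $P_B\to B/t^n$ at $\gamma$ is a
coset of $t^n\Lambda_\gamma/t^{n+c}\cO^d$, which has length
$cd-\ell(\gamma)$. The same holds for $P_A\to A/t^n$. By Lemma
\ref{lem:coset}, the function $\ell$ is constructible on both bases, and
\[
\int_{B/t^n}\LL^{cd-\ell}\,d\tau=[P_B]=[P_A]
=\int_{A/t^n}\LL^{cd-\ell}\,d\tau .
\]
Multiply by $\LL^{\theta-cd+d-nd}$ and use \eqref{eq:density}.
\end{proof}

\section{The McKay correspondence for non-linear actions}
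\label{sec:nonlinear}

Let $q\colon\fY\to\fX$ be as in the introduction. Fix a chart $(z,h)$ of
$X$, with $h\ne0$, which avoids the boundary and pulls back to a free
chart of $Y$.

We recall the untwisting varieties of \cite{Y16}. Choose an equivariant
immersion of $Y$ into a linear representation $V$, and let $E$ be a
$G$-cover of $D$. Let $V^{|F|}$ be the affine space over $D$ whose module
of sections is $\Xi_E$. Evaluation gives a morphism
$V^{|F|}\times_DF\to V$, which induces
$V^{|F|}_{K(F)}\cong V_{K(F)}$. Inside the preimage of $Y$, take the
closure of the generic fiber. This is $H$-stable, and its image in
$V^{|F|}$ is the \emph{untwisting variety} $Y^{|F|}$. (If it is
reducible, we keep all its components.) The following properties are
immediate from the construction.
\begin{itemize}
\item[(U1)] The arcs of $Y^{|F|}$ are the $G$-arcs $E\to Y$, compatibly
with the maps to $X$ and with the actions of $C_G(H)$. Since
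$\Xi_E\cap t^nV(\cO_F)=t^n\Xi_E$, congruences and the modules $T_\gamma$
also correspond.
\item[(U2)] After extending scalars to $K(F)$, the morphism
$Y^{|F|}\to X$ becomes $Y\to X$.
\end{itemize}
The normalization of $Y^{|F|}$, with the centered log structure crepant
over $\fX$, is $\fY^{|F|,\nu}$.

\begin{defn}\label{def:family}
Let $S$ be a constructible subset of $\Cov$, or all of it. Let
$B_m^S\subset J^GY$ consist of the $G$-arcs with source in $S$ and
$\ord h=m$ which send closed points into the center. Put
\[
M_\st^{G,S}(\fY):=\sum_{m\ge0}\int_{B_m^S}\LL^{\ff_\fY}\,d\mu .
\]
We call this the \emph{integral in families}
$\int_SM_{\st,C_G(H)}(\fY^{|F|,\nu})\,d\tau$.
\end{defn}

By (U1), the fiber of $B_m^S/t^n\to S$ over $E$ consists of truncated
arcs of $Y^{|F|}$ modulo $C_G(H)$. So we are taking the classes of the
total spaces of the jets of untwisting varieties. The second assertion
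below says that this family has the asserted value at each cover. Thus
the two assertions together are Theorem \ref{thm:intro}.

\begin{thm}\label{thm:main}
Put $A_m^S:=q(B_m^S)$.
\begin{enumerate}
\item We have
$M_\st^{G,S}(\fY)=\sum_m\int_{A_m^S}\LL^{\ff_\fX}\,d\mu$. For $S=\Cov$,
this equals $M_\st(\fX)$.
\item For every $G$-cover $E$ of $D$, we have
$M_\st^{G,\{E\}}(\fY)=M_{\st,C_G(H)}(\fY^{|F|,\nu})$.
\end{enumerate}
\end{thm}

\begin{proof}
(1) By Lemma \ref{lem:bij}, the map $B_m^S\to A_m^S$ is bijective, and
$A_m^S=A_m$ when $S=\Cov$. By Section \ref{sec:moduli}, the set $A_m^S$
is a cylinder and $A_m^S\to B_m^S/t^n$ is constructible. Apply
Proposition \ref{prop:change}, sum over $m$, and use \eqref{eq:Mst}.

(2) Put $N:=Y^{|F|,\nu}$ and $C:=C_G(H)$. By (U2), the morphism
$Y^{|F|}\to X$ is \'etale over $X[1/th]$. Normalization is finite and
does not change this locus. So $(z,h)$ is a chart of $N$, and $N$ and
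$Y^{|F|}$ have the same arcs with $h\ne0$.

Let $B$ be the set of $C$-orbits of centered arcs of $N$ with $\ord h=m$.
We regard it as a subset of $J^CN$, consisting of $C$-arcs whose source
is the trivial cover. By (U1) and Lemma \ref{lem:bij}, it maps
bijectively onto $A_m^{\{E\}}$. For large $n$, the map
$A_m^{\{E\}}\to B/t^n$ factors through a truncation by Corollary
\ref{cor:lift}. It is constructible, since its graph is the image of a
cylinder of $N$. Apply Proposition \ref{prop:change} to
$\fY^{|F|,\nu}\to\fX$ and the group $C$, sum over $m$, and compare with
(1).
\end{proof}

Both identities were proved term by term, so they include the divergent
case.

\section{The McKay correspondence for linear actions}\label{sec:linear}

In this section only, we impose before completion one more relation. It
is a standing requirement in \cite[Section 2.3]{Y16}, and the Poincar\'e
polynomial respects it.
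\begin{itemize}
\item[(R)] If each fiber of a morphism $Z\to T$ of varieties receives a
morphism, which is a homeomorphism, from the quotient of $\bA^i_k$ by a
finite linear group, then $[Z]=[T]\LL^i$.
\end{itemize}

Let $G$ act linearly and faithfully on $V=\bA^d_D$, $d\ge1$. Let $W$ be
either the special fiber $V_0$ or its origin. The $G$-arcs $E\to V$
centered in $W$ form a module $\Xi_E^W$ between $t\Xi_E$ and $\Xi_E$. Put
$e(E):=\dim\Xi_E^W/t\Xi_E$. For $W=V_0$ we have $e=d$. For the origin we
define $\bw_V:=e-\bv_V$.

\begin{cor}\label{cor:linear}
If $\fY=(V,0,W)\to\fX$ is the crepant quotient morphism, then
\[
M_\st(\fX)=\int_{\Cov}\LL^{e-\bv_V}\,d\tau .
\]
\end{cor}

\begin{proof}
Here $T_\gamma=\Xi_E$, so $\ff_\fY(\gamma)=-\bv_V(E)$. Every cover
carries a centered $G$-arc with $h\ne0$. By (C1), it follows that $\bv_V$
is constructible on each constructible $S\subset\Cov$. We will see that
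$e$ is too. By Theorem \ref{thm:main}, it then suffices to prove
$M_\st^{G,S}(\fY)=[S]\LL^{e-\bv_V}$ when both functions are constant on
$S$. Assume from now on that $\bv_V$ is constant on $S$.

\emph{Step 1: arcs on which $h$ is small.} We may assume that $h$ has
degree $\delta\ge1$. Let $h_\delta$ be its leading form. The minimum of
$\ord h_\delta$ on a lattice is the least order of its coefficients in a
basis, so it is the same on $\Xi_E$ and on $\cO_F\Xi_E$. The latter
contains $\det(\xi_1,\dots,\xi_d)\cO_F^d$. Hence the minimum is at most
some $b\ge0$ independent of $E\in S$. It is attained at a vector $\xi_0$
belonging to a basis of $\Xi_E$. For $\xi\in\Xi_E$ we can write
$h(\xi+s\xi_0)=h_\delta(\xi_0)\prod_{i=1}^\delta(s-s_i)$ with
$s_i\in\overline K$. Therefore, for $m\ge b$ and
$j:=\lfloor(m-b)/\delta\rfloor$,
\begin{equation}\label{eq:small}
\{s\in\cO\mid\ord h(\xi+s\xi_0)>m\}
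\text{ meets at most $\delta$ classes modulo $t^j$.}
\end{equation}

Let $Z_n$ be the set of classes modulo $t^n$ of all centered $G$-arcs
with source in $S$, and put $Z_0:=S$. Once $j>n$, \eqref{eq:small} shows
that every such class has a representative with $\ord h\le m$. So $Z_n$
is constructible by Section \ref{sec:moduli}. Its fiber over $E$ is
$(\Xi_E^W/t^n\Xi_E)/\Aut(E)$. As $\Xi_E\to X(\cO)$ is a polynomial map,
this identification is constructible over any algebraically closed field
over which $E$ is defined. In particular $e$, the fiber dimension of
$Z_1\to S$, is constructible. Assume that it is constant too.

\emph{Step 2: the class of $Z_n$.} We claim that $[Z_{n+1}]=[Z_n]\LL^i$,
where $i=e$ for $n=0$ and $i=d$ otherwise. By Noetherian induction, it
suffices to prove this over a dense open subset of a given irreducible
variety $T\subset Z_n$. Let $\zeta\in T(\UU)$ be generic, let $\kappa$ be
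the perfect closure of $k(\zeta)$, and put
$\Gamma:=\Gal(\bar\kappa/\kappa)$. By (C3), the point $\zeta$ is
represented by a cover with a truncated $G$-arc, $(E,\xi)$, defined over
$\bar\kappa$. The centered lifts of $\xi$ to the next level form an
affine space $\mathsf A$ of dimension $i$. The fiber of $Z_{n+1}$ over
$\zeta$ is $\mathsf A/C$, where $C:=\Aut(E,\xi)$ acts by affine maps. To
make this action linear, let $\mathcal L$ be the space of affine
functions on $\mathsf A$, and put $R:=(\mathrm{Sym}\,\mathcal L)^C$.

Each $\sigma\in\Gamma$ fixes $\zeta$, so the conjugate of $(E,\xi)$ by
$\sigma$ is isomorphic to $(E,\xi)$. This gives a semilinear affine
automorphism of $\mathsf A$, unique up to $C$, which induces $\sigma$ on
the fiber. Thus $\Gamma$ acts semilinearly on the graded ring $R$. The
action is continuous: an element of given degree is determined by the
function it induces on the fiber, and this function is constructible over
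a finite extension of $\kappa$. By Galois descent, $Q:=\Spec R^\Gamma$ is
a $\kappa$-form of the linear quotient $\bA^{i+1}/C$.

The element $1\in\mathcal L$ gives a function $\lambda$ of degree one on
$Q$. Over $\bar\kappa$, the locus $\lambda^{-1}(0)$ receives a
homeomorphism from the linear quotient $\bA^i/C$. Its complement is
$\mathbb G_m\times\lambda^{-1}(1)$. The locus $\lambda^{-1}(1)$ is in
constructible bijection with the fiber over $\zeta$; the bijection is
$\Gamma$-equivariant, hence defined over $\kappa$. These data spread out
over $T$ after shrinking $T$ and passing to a purely inseparable cover.
Applying (R) to $Q$ and to $\lambda^{-1}(0)$, we get
\[
[T]\LL^{i+1}=[T]\LL^i+(\LL-1)\,[Z_{n+1}|_T].
\]
Since $\LL-1$ is invertible in $\cR$, the claim follows.

\emph{Step 3: passing to the limit.} By Step 2,
$[Z_n]\LL^{d-nd-\bv_V}=[S]\LL^{e-\bv_V}$ for $n\ge1$. Fix $m\ge b$ and
take $n$ large. By \eqref{eq:small}, the locus $\ord h>m$ in $Z_n$ has
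dimension at most $\dim S+nd-j$. So $[S]\LL^{e-\bv_V}$ differs from
$\sum_{m'\le m}\int_{B_{m'}^S}\LL^{\ff_\fY}\,d\mu$ by a term of dimension
at most $\dim S+d-\bv_V-j$. This tends to $-\infty$ as $m\to\infty$.
\end{proof}

\begin{rem}\label{rem:w}
In \cite{Y16}, the weight is defined with $\codim(V_0^H,V_0)$ in place of
$e$. The two agree exactly when the reduction map $\Xi_E\to V_0^H$ is
surjective. This holds for permutation representations and for
representations defined over $k$, since fixed vectors then lift to
invariant sections. Whether they always agree is asked in
\cite[Section 7]{Y21}, and the answer is no. Let $k$ have characteristic
two, let $\cO_D=W(k)$, and let $G=\{\pm1\}$ act on $\bA^1_D$ by
multiplication. For $K(E)=K(D)(\sqrt2)$ we have $\Xi_E=\sqrt2\,\cO_D$. So
$e=1$, although $V_0^G=V_0$.
\end{rem}

\section{A wild example with monodromy}\label{sec:example}

We show that Theorem \ref{thm:intro} fails for the pointwise integral.
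Let $k$ be uncountable of characteristic $p>2$, and let $\cO_D=k[[t]]$.
Take $X=\Spec\cO_D[x]$ with zero boundary and with the origin as center,
so that $M_\st(\fX)=1$. Let $Y$ be the normalization of $X$ in the
extension $y^p-y=x^{-2}$, with $G=\mathbb Z/p\mathbb Z$ and the crepant
structure $\fY$. We use the chart $z=h=x$.

For an arc $x=at+bt^2+\cdots$ in $A_1$, we have
\[
x^{-2}\equiv a^{-2}t^{-2}-2a^{-3}b\,t^{-1}\mod\cO .
\]
By Artin--Schreier theory, two such arcs give the same cover exactly when
these polar parts agree, that is, when the pairs $(a,b)$ agree up to a
common sign. So the covers which arise form a set $S$ of dimension two,
and each comes from two classes modulo $t^3$. Put
$\Phi(E):=M_{\st,G}(\fY^{|F|,\nu})$. By Theorem \ref{thm:main}, for
$E\in S(k)$ the value $\Phi(E)$ is $2\LL^{-2}$ plus a sum of terms of the
form $[Z]\LL^i$.

Suppose that the pointwise integral
$\sum_\alpha[\Phi^{-1}(\alpha)]\,\alpha$ is defined, so that $\Phi$ has
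countably many values and constructible level sets. One level set then
meets $S$ in dimension two. The Poincar\'e series of its term has either
positive degree, or degree zero and leading coefficient at least $2$. All
other nonzero terms have positive leading coefficients. Hence the sum is
not $1$.

The source of the discrepancy is that $A_1/t^3\to S$ is a connected
double covering, whose class is not $2[S]$.

\section{Hyperplanes in permutation representations}
\label{sec:hyperplane}

\begin{proof}[Proof of Theorem \ref{thm:hyperplane}]
We work over $\cO_D$. An equivariant point of $V(\cO_F)$ is given by
arbitrary elements $a_j\in\cO_{C_j}$, $1\le j\le l$; its coordinates in
the orbit of $j$ are the conjugates of $a_j$. Hence
$\Xi_E=\prod_j\cO_{C_j}$, and the squared determinant of a basis is, by
definition, the discriminant of this algebra. So
\[
\bv_V(E)=\frac12\sum_jd_{C_j/D}.
\]

Write $f(\Xi_E)=t^s\cO_D$. The kernel of $f$ on $\Xi_E$ is the tuning
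module of $V'$. Extend a basis of the kernel to a basis of $\Xi_E$ by one
vector on which $f$ equals $t^s$. Choose $i$ with $f_i$ a unit, and
replace the coordinate $x_i$ of $V$ by $f$. This change is invertible
over $\cO_D$, and the other coordinates restrict to coordinates on $V'$.
The matrix of our basis is now block triangular, so
\[
\bv_V(E)=\bv_{V'}(E)+s .
\]

It remains to find $s$. On $\Xi_E$, the form $f$ is
$\sum_jf_j\Tr_{C_j/D}(a_j)$. As in \cite{Y16}, we use the definition of
the different: $\Tr(\cO_{C_j})\subset t^n\cO_D$ if and only if $t^{-n}$
lies in the inverse different. Since $C_j\to D$ is totally ramified, its
different exponent is $d_{C_j/D}$, and the condition reads
$n[C_j:D]\le d_{C_j/D}$. Therefore
\[
s=\min_j\left(\ord f_j+
\left\lfloor\frac{d_{C_j/D}}{[C_j:D]}\right\rfloor\right).\qedhere
\]
\end{proof}

\section{Concluding remarks}

We have given $\Cov$ only a constructible structure, which is all that
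the measure $\tau$ requires. We do not claim that it represents a moduli
functor, as is asked for mixed characteristic in \cite[Section 8]{Y21}.
Nor have we treated the general Deligne--Mumford stacks of \cite{Y24}.
Since Lemma \ref{lem:hensel} is local, it would be natural to try to
extend the present argument to them.

\end{document}
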